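# Sharp lifespan and wave breaking for 2D and 3D water-waves in a thin layer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study gravity water-waves over a flat bottom when the depth $\delta$ tends to zero while gravity and the initial velocity stay fixed. The limit model is the pressureless shallow-water system, which forms its first caustic at an explicit time $t_c$. For an open and dense set of smooth data, in two and three dimensions, we prove that the lifespan of the solution of the Zakharov equations converges to $t_c$. More precisely, for every $T>t_c$ and small $\delta$, either the flow becomes singular before $T$, or the surface overturns and a volume of water of order $\delta$ lies above air. The initial slope is $O(\delta)$, and in three dimensions it can be zero. The proof rests on an energy estimate localized to sublevel sets of the velocity potential.

## 1 Introduction

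### 1.1 General setting

The shallow-water equations are used to propagate long waves, and also to predict where they break: a wave is declared broken when the model forms a shock. For the free surface Euler equations, this practice raises two questions: 1) does the exact solution exist until the model becomes singular, and 2) does it break at that moment? Earlier work falls into four groups.

- *Lower bounds on the lifespan.* After the analytic theory of Kano and Nishida [15], the shallow-water limit was justified in Sobolev spaces by Li [17], Iguchi [14], and Alvarez-Samaniego and Lannes [3], whose theorem is uniform in all the physical parameters. Large topography is treated in [20, 11]. Small localized 3D waves over a flat bottom are global [23]. None of these results bounds a lifespan from above.
- *Breaking for models.* Explicit criteria are known for hyperbolic and weakly dispersive equations; see [7, 13, 18]. They do not transfer to the Euler equations, since the models lose their justification as the singularity forms.
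- *Breaking for the full equations.* Castro, Córdoba, Fefferman, Gancedo and López-Fernández [5] constructed waves that overturn, and splash singularities were constructed in [6, 8]. These constructions solve the equations for a short time near a prescribed critical configuration, so the initial surface is already steep or close to self-contact.
- *Formal theory of fast layers.* Colliding streams eject a jet [4]. Edwards, Howison, Ockendon and Ockendon [10] discussed this phenomenon for shallow water at large Froude number.

We answer both questions for layers whose depth tends to zero at fixed gravity and fixed velocity. We have found no published criterion, for the full equations, that deduces breaking from gently sloping data.

### 1.2 Presentation of the results

Let $d\in\{1,2\}$ and $g>0$. The fluid occupies a domain $\Omega(t)\subset\mathbb R^d\times(0,\infty)$ between the bottom $z=0$ and a free surface $\Gamma(t)$ that moves with the fluid. Its velocity $\mathbf u=(u,w)=\nabla\Phi$ and pressure $p$ satisfy
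$$
\Delta\Phi=0,\qquad \partial_t\Phi+\tfrac12|\mathbf u|^2+p+gz=0,\qquad w|_{z=0}=0,\qquad p|_{\Gamma(t)}=0. \tag{1.1}
$$
The initial data are
$$
\Omega(0)=\{0<z<\delta h_0(x)\},\qquad \Phi(0)|_{\Gamma(0)}=\psi_0,\qquad h_0=1+\zeta_0, \tag{1.2}
$$
where $\zeta_0,\psi_0\in H^\infty(\mathbb R^d)$ are fixed, $\inf h_0>0$ and $\psi_0\not\equiv0$. While $\Gamma(t)$ is a graph, (1.1) is the Zakharov system studied in [3].

In the formal limit $\delta\to0$, particles follow the lines $X_t(\alpha)=\alpha+t\nabla\psi_0(\alpha)$. Let $\lambda(\alpha)$ be the smallest eigenvalue of $\nabla^2\psi_0(\alpha)$. The first caustic forms at
$$
t_c=-1/\min\lambda\in(0,\infty).
$$

**Assumption 1.1.**

**i.** The minimum of $\lambda$ is attained at a single point. There $\lambda$ is a simple eigenvalue and $\nabla^2\lambda>0$.

**ii.** Take this point as origin and write $\alpha=(a,b)$, the $a$-axis being the eigendirection. Then
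$$
\vartheta:=\partial_a\Big(\frac{h_0}{1+t_c\,\partial_b^2\psi_0}\Big)(0)\neq0 .
$$
If $d=1$, there is no variable $b$ and the condition reads $h_0'(0)\ne0$.

This assumption holds on an open and dense set of data (Appendix A). Under it, we prove in Section 5 that the lifespan $T_\delta^*$ of the solution of the Zakharov system satisfies
$$
\lim_{\delta\to0}T^*_\delta=t_c .
$$
The upper bound comes from a stronger statement. Let $\Omega^\sharp(t)$ be the *overhang*, that is, the set of fluid points that cannot be joined to the bottom by a vertical segment of fluid. Theorem 5.1 states that any classical solution existing up to a time $T>t_c$, whether or not its surface is a graph, satisfies $\int_0^T|\Omega^\sharp(t)|\,dt\ge c\delta$.

The reason is a conflict between two laws. Bernoulli's law forces the front created at the caustic to move at the arithmetic mean of the two incoming velocities. The water absorbed by this front has their mass-weighted mean velocity. Without overhang, this water would have to stay above the front, which is impossible. The difference between these two laws is familiar from the adhesion model in cosmology [12]. The difficulty is to exploit it with no information on the regularity of the flow after $t_c$.

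In Section 2 we show, by Serre's compensated integrability [21, 22], that the pressure is negligible, and we describe the caustic. Section 3 contains the key estimate: the fluid in a sublevel set of a suitably corrected potential receives almost no energy from the rest. It is a localized form of the relative energy method [9]. Section 4 identifies the limit of flows without overhang, and Section 5 contains the main theorems.

The regime considered is one of large Froude number (Appendix A). We prove nothing for bounded Froude numbers, and we do not decide whether the surface overturns or the flow first becomes singular in another way.

### 1.3 Notations

- We write $\mathbf x=(x,z)$, $n=d+1$, $\langle\mathbf x\rangle=(1+|\mathbf x|^2)^{1/2}$ and $D_t=\partial_t+\mathbf u\cdot\nabla$. Balls centered at the origin are denoted by $B_R$.
- Constants $c,C$, and those implicit in $\lesssim$, never depend on $\delta$.
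- The push-forward of a measure by $X_t$ is denoted by $(X_t)_\#$.
- The Hopf–Lax solution of $\partial_tS+\frac12|\nabla S|^2=0$ with datum $\psi_0$ is
$$
S(t,x)=\min_\alpha F(\alpha;t,x),\qquad F(\alpha;t,x)=\psi_0(\alpha)+\frac{|x-\alpha|^2}{2t}.
$$
It is smooth for $t<t_c$.

## 2 Preliminary results

### 2.1 Classical solutions

**Definition 2.1.** A *classical solution* on $[0,T]$ is a solution of (1.1)–(1.2) with the following properties.

- The flow $\mathbf X_t$ of $\mathbf u$ is a $C^2$ embedding of $\overline{\Omega(0)}$ onto $\overline{\Omega(t)}$. It maps the bottom onto itself and $\Gamma(0)$ onto $\Gamma(t)\subset\{z>0\}$.
- $\Phi$ is $C^2$ in $(t,\mathbf x)$ up to the boundary, and $\Phi$, $\partial_t\Phi$, $\mathbf u$ are bounded.
- $\int_{\Omega(t)}|\mathbf u|^2\le\int_{\Omega(0)}|\mathbf u|^2+g\delta^2\int\zeta_0^2$.

The last property follows from the conservation of energy. The bounds in the second one may depend on $\delta$ in any way.

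**Lemma 2.1.** For small $\delta$, every classical solution satisfies:

**i.** $\sup|\Phi(0)-\psi_0|\lesssim\delta^2$ and $\int_{\Omega(0)}|\mathbf u-(\nabla\psi_0,0)|^2\lesssim\delta^3$;

**ii.** $p\ge0$, $\ \Phi\ge-C$ and $\ \Phi(t,x,0)\le S(t,x)+C\delta^2$;

**iii.** $\int_{\Omega(t)}\big(|\mathbf u|^2+\langle\mathbf x\rangle^{-n}+(z-\frac12)_+^2\big)\lesssim\delta$.

*Proof.* We reflect the flow evenly across the bottom. The doubled domain lies in a slab, so the maximum principle holds for bounded functions.

**i.** The function $f=\Phi(0)-\psi_0$ vanishes on the boundary of the doubled domain, and $\Delta f=-\Delta\psi_0$. Comparison with $C(\delta^2\max h_0^2-z^2)$ gives the first bound. The identity $\int|\nabla f|^2=\int f\Delta\psi_0$ and Poincaré's inequality give the second.

**ii.** As in [24], $p=-\partial_t\Phi-\frac12|\mathbf u|^2-g|z|$ is superharmonic and vanishes on the boundary, so $p\ge0$. A surface particle of height $Z(t)$ satisfies $D_t\Phi\ge\frac12\dot Z^2-gZ$, and
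$$
\int_0^t\big(\tfrac12\dot Z^2-gZ\big)dt'=\int_0^t\big(\tfrac12\dot Z^2-g(t-t')\dot Z\big)dt'-gtZ(0)\ge-C .
$$
Thus $\Phi\ge-C$ on the surface, hence everywhere. Along a line on the bottom traveled at constant velocity $v$, the derivative of $\Phi$ is $v\cdot u-\frac12|u|^2-p\le\frac12|v|^2$. Integrating and using **i** gives the last bound.

**iii.** The bound on $\mathbf u$ follows from **i** and Definition 2.1. Since the flow preserves volume, $\int_{\Omega(0)}|\mathbf X_t-\mathrm{id}|^2\lesssim\delta$. Therefore $\int_{\Omega(t)}f^2\le2\int_{\Omega(0)}f^2+C\delta$ for every fixed Lipschitz function $f$. Take $f=\langle\mathbf x\rangle^{-n/2}$ and $f=(z-\frac12)_+$. ∎

### 2.2 The pressure

We use Serre's inequality [21, 22]. Let $\mathcal A$ be an integrable, compactly supported field of nonnegative symmetric $(n+1)\times(n+1)$ matrices on $\mathbb R^{n+1}$, whose divergence is a finite measure. Then
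$$
\int(\det\mathcal A)^{1/n}\le C_n\|\operatorname{div}\mathcal A\|_{\mathcal M}^{1+1/n}. \tag{2.1}
$$

**Proposition 2.1.** For every $R$, classical solutions satisfy
$$
\int_0^T\!\!\int_{\Omega(t)\cap B_R}p\le C_R\,\delta^{1+1/n}.
$$

*Proof.* The field $\mathbf B=\mathbf x\langle\mathbf x\rangle^{-n}$ is tangent to the bottom, and $\nabla\cdot\mathbf B=n\langle\mathbf x\rangle^{-n-2}$. We have
$$
\frac d{dt}\int_\Omega\mathbf B\cdot\mathbf u=\int_\Omega\big(\mathbf u\cdot(\mathbf u\cdot\nabla)\mathbf B+p\,\nabla\cdot\mathbf B-gB_z\big).
$$
The decay of $\mathbf B$ allows one to remove a cutoff at infinity. By Lemma 2.1.iii, every integral except the pressure term is $O(\delta)$. Since $p\geq0$, we get $\int_0^T\int_{\Omega\cap B_R}p\le C_R\delta$ for all $R$.

Consider now the tensor equal to $(1,\mathbf u)^{\otimes2}+\operatorname{diag}(0,pI_n)$ in the doubled domain and to zero outside. It is nonnegative, with determinant $p^n$ in the fluid. Its space-time divergence is the weight of the fluid. There is no boundary term, because the surface is material and $p$ vanishes on it.

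Multiply this tensor by $1_{(0,T)}(t)$ and by a smooth cutoff equal to one on $B_R$. By the previous bound and Lemma 2.1.iii, the divergence of the product has mass $O(\delta)$. Apply (2.1). ∎

### 2.3 The first caustic

Fix a small $s>0$ and put
$$
t_\pm=t_c\pm s,\qquad \epsilon=g^2s^3,\qquad K(t,x)=\{\alpha:F(\alpha;t,x)\le S(t,x)+\epsilon\}.
$$
The margin $\epsilon$ will absorb the action that a particle can lose in free flight between $t_-$ and $t_+$.

We call $(t,x)$ *regular* if $K(t,x)$ is contained in an open convex set on which $I+t\nabla^2\psi_0>0$. Regular points form an open set $\mathcal R$. At such a point the minimizer $\alpha^*$ is unique, $x=X_t(\alpha^*)$, $S$ is smooth, and $\nabla S=\nabla\psi_0(\alpha^*)$. Let $G_t$ be the set of these minimizers at time $t$.

For any $\alpha^*$ and $x=X_t(\alpha^*)$, Taylor's formula gives
$$
F(\alpha)-F(\alpha^*)=\int_0^1(1-\theta)\big(t^{-1}I+\nabla^2\psi_0\big)\big(\alpha^*+\theta(\alpha-\alpha^*)\big)[\alpha-\alpha^*]^2\,d\theta. \tag{2.2}
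$$
The right-hand side is nonincreasing in $t$, so $G_t$ shrinks as $t$ increases.

**Lemma 2.2.** Under Assumption 1.1, there exist $\Xi\in C_c^\infty(\mathbb R^{1+d})$ and $C$, independent of $s$, such that for small $s$:

**i.** if $t\le t_+$ and $|\alpha|\ge C\sqrt s$, then $\alpha\in G_t$;

**ii.** if $(t_+,x)\notin\mathcal R$, then $|\Xi(t_+,x)|\le Cs^{21/10}$;

**iii.** $\displaystyle\Big|\int_{\mathbb R^d\setminus G_{t_+}}\Xi(t_+,X_{t_+}(\alpha))\,h_0(\alpha)\,d\alpha\Big|\ge C^{-1}s^{2+d/2}$.

*Proof.* We treat $d=2$. For $d=1$, delete $b$ and $x_2$.

**Step 1.** For $t\le t_+$, Assumption 1.1 gives $t^{-1}+\lambda(\alpha)\ge c\min(1,|\alpha|^2)-Cs$. By (2.2),
$$
F(\alpha)-F(\alpha^*)\ge|\alpha-\alpha^*|^2\big(c\min(1,|\alpha|^2+|\alpha^*|^2)-Cs\big).
$$
If $|\alpha^*|\ge C_0\sqrt s$ with $C_0$ large, then $\alpha^*$ is the minimizer and $K$ lies within distance $O(s)$ of it. This proves **i**. If $|\alpha^*|\le C_0\sqrt s$, the same inequality shows that $F(\alpha)\le F(\alpha^*)+\epsilon$ implies $|\alpha|\lesssim\sqrt s$. The rest of the proof therefore takes place in $|\alpha|\lesssim\sqrt s$.

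**Step 2.** Near the caustic point, $F$ is strongly convex in $b$. Its minimum in $b$ is attained at the solution $b(a)$ of $b+t\partial_b\psi_0(a,b)=x_2$, and $b'(a)=O(|\alpha|)$. Put
$$
W(a)=tF(a,b(a);t,x),\qquad Y(a)=a+t\partial_a\psi_0(a,b(a)).
$$
Then $W'=Y-x_1$, and
$$
Y'=\frac{\det(I+t\nabla^2\psi_0)}{1+t\partial_b^2\psi_0}
$$
is the product of $1+t\lambda$ and a smooth positive function. Hence $Y'''>0$, and $Y'$ has a unique minimum point $a_0$. With $r=a-a_0$,
$$
Y=Y_0-qr+kr^3+lr^4+O(r^5),\qquad k\geq c>0,
$$
where $a_0,Y_0,q,k,l$ are smooth functions of $(t,x_2)$. Near the caustic point we set
$$
\Xi(t,x)=x_1-Y_0-\frac{lq^2}{5k^2},
$$
and we extend $\Xi$ by a cutoff.

From now on $t=t_+$, so that $r=O(\sqrt s)$ and $q=O(s)$. With $\varpi=r^2-q/k$ and a constant $W_0$,
$$
W=W_0-\Xi r+\tfrac k4\varpi^2+\tfrac l5\,r\,\varpi\,(r^2+q/k)+O(s^3).
$$
By Young's inequality,
$$
-\Xi r-Cs^3\le W-W_0\le-\Xi r+C\varpi^2+Cs^3. \tag{2.3}
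$$

**Step 3.** Let $\kappa=s^{7/10}$ and suppose $|\Xi|\ge C_1\kappa^3$, with $C_1$ large. We claim that $Y'\gtrsim\kappa^2$ on an open interval containing the projection of $K$ on the $a$-axis.

This is clear if $q\le-\kappa^2$. Otherwise assume $\Xi>0$, the other sign being symmetric, and put $r_1=\max(\kappa,\sqrt{q_+/k})$. Then $|\varpi(r_1)|\lesssim\kappa^2$. By (2.3), points of $K$ satisfy $\Xi r\ge\Xi r_1-C\kappa^4$, so $r\ge\frac34r_1$. For $r>\frac23r_1$ we have $Y'=-q+3kr^2(1+O(\sqrt s))\gtrsim\kappa^2$, which proves the claim.

On $K$ one also has $|b-b(a)|\lesssim s^{3/2}$, and hence $|b-b(a_0)|\lesssim s$. Since $\nabla\lambda=O(\sqrt s)$, we find $1+t\lambda\ge c\kappa^2-Cs^{3/2}>0$ on an open rectangle containing $K$. The point is regular, and **ii** follows.

**Step 4.** The labels outside $G_{t_+}$ have measure $O(s^{d/2})$. By **ii**, those that minimize $F(\cdot;t,X_t(\alpha))$ contribute $O(s^{21/10+d/2})$ to the integral in **iii**.

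For fixed $x_2$, the other labels exist only if $q>0$. They form the interval $(r_-,r_+)$ given by the equal-area rule
$$
Y(r_\pm)=\xi,\qquad\int_{r_-}^{r_+}(Y-\xi)\,dr=0 .
$$
The point $(\xi,x_2)$ has two minimizers, so **ii** gives $\Xi(t,Y,x_2)=Y-\xi+O(s^{21/10})$.

Moreover $h_0\,d\alpha=\varrho\,dr\,dx_2$, where $\varrho=h_0/(1+t\partial_b^2\psi_0)$ satisfies $\partial_r\varrho=\vartheta+O(\sqrt s)$. Put $r_0=\sqrt{q/k}$. Rescaling $r$ by $r_0$ shows that $r_\pm=\pm r_0(1+o(1))$ and $Y-\xi=kr(r^2-r_0^2)+o(r_0^3)$. The constant part of $\varrho$ drops out by the equal-area rule, so
$$
\int_{r_-}^{r_+}(Y-\xi)\varrho\,dr=-\big(\tfrac4{15}\vartheta+o(1)\big)kr_0^5 .
$$
Finally, $q\ge cs$ on an $x_2$-interval of length $c\sqrt s$, because $1+t_+\lambda\le-cs$ for $|\alpha|\le c\sqrt s$. Integration in $x_2$ gives **iii**. ∎

## 3 Energy estimates on sublevel sets of the potential

### 3.1 The basic inequality

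For $y\in\mathbb R^d$ and $t<\tau$, let
$$
A(t,\mathbf x)=\frac{|x-y|^2+z^2}{2(\tau-t)}-\frac g2(\tau-t)z-\frac{g^2(\tau-t)^3}{24}.
$$
This is the action of the ballistic path from $(t,\mathbf x)$ to $(\tau,y,0)$, and $\partial_tA=\frac12|\nabla A|^2+gz$. The corrected potential $\Theta=\Phi+A$ therefore satisfies
$$
D_t\Theta=\tfrac12|\nabla\Theta|^2-p. \tag{3.1}
$$
Since $\Phi\ge-C$, each set $\{\Theta<c_1\}$ lies in a ball independent of $\delta$, as long as $t$ stays away from $\tau$.

**Proposition 3.1.** Let $0\le t_1<t_2<\tau$, $t_2\le T$ and $c_0<c_1$. Let $U(t,x)$ be a smooth vector field independent of $\delta$, and let $\chi$ be a $C^1$ function on the fluid domain with $0\le\chi\le1$. Put
$$
\mathbf U=(U,0),\qquad e=\tfrac12|\mathbf u-\mathbf U|^2+gz+\chi .
$$
Assume that on $[t_1,t_2]$
$$
|\partial_tU+U\cdot\nabla U|^2\lesssim\chi,\qquad D_t\chi\lesssim e+p. \tag{3.2}
$$
Then
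$$
\sup_{t_1\le t\le t_2}\int_{\{\Theta(t)<c_0\}}e\ \lesssim\int_{\{\Theta(t_1)<c_1\}}e(t_1)+\delta^{1+1/n}.
$$

*Proof.* Let $\gamma$ be smooth and nonincreasing, equal to $1$ below $c_0$ and to $0$ above $c_1$. Put $\mathbf v=\mathbf u-\mathbf U$. The work of gravity cancels, and
$$
D_te=-\mathbf v\cdot\nabla p-\mathbf v\cdot D_t\mathbf U+D_t\chi .
$$
We use (3.1) and integrate the pressure term by parts. There is no boundary term, since $p=0$ on the surface and $\mathbf v$ is tangent to the bottom. We obtain
$$
\frac d{dt}\int\gamma(\Theta)e=\int\tfrac12\gamma'|\nabla\Theta|^2e+\int\gamma'p\,(\mathbf v\cdot\nabla\Theta-e)+\int\gamma\,\big(D_t\chi-\mathbf v\cdot D_t\mathbf U-p\nabla\cdot U\big).
$$
The first integral is nonpositive. For the second, $\nabla\Theta=\mathbf v+\mathbf U+\nabla A$ gives
$$
\mathbf v\cdot\nabla\Theta-e\ge-\tfrac12|\mathbf U+\nabla A|^2-gz-\chi\ge-C
$$
on the support of $\gamma(\Theta)$. Since $\gamma'\le0\le p$, this integral is at most $C\int_{B_R}p$. By (3.2), the third integral is at most $C\int\gamma(e+p)$. Gronwall's lemma and Proposition 2.1 conclude the proof. ∎

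The localization thus creates no uncontrolled flux, however irregular the flow is outside the sublevel set.

### 3.2 Application before and after the caustic

**Corollary 3.1.** Let $t_+<T$, and let $(t_0,x_0)$ satisfy either $0<t_0<t_c$, or $t_c\le t_0<t_+$ and $(t_0,x_0)\in\mathcal R$. There are a neighborhood $\mathcal O$ of this point and parameters $\tau,y,c_0$ and $\eta>0$, all independent of $\delta$, such that for small $\delta$
$$
\Theta(t,x,0)\le c_0-\eta\ \text{ on }\mathcal O,\qquad
\iint_{\{\Theta<c_0,\ (t,x)\in\mathcal O\}}\big(|\mathbf u-(\nabla S,0)|^2+z\big)\lesssim\delta^{1+1/n}. \tag{3.3}
$$

*Proof.* **Before the caustic.** On $[0,t_2]$ with $t_2<t_c$, take $\tau=T+1$, $y=0$, $U=\nabla S$, and $\chi=\beta(\Phi-S)$ with $\beta(r)=r^2/(1+r^2)$. Call the resulting energy density $e^0$ and the corrected potential $\Theta^0$. Condition (3.2) holds because
$$
D_t(\Phi-S)=\tfrac12|\mathbf u-\mathbf U|^2-p-gz .
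$$
Proposition 3.1 and Lemma 2.1.i give, for every level $c_0$,
$$
\sup_{0\le t\le t_2}\int_{\{\Theta^0<c_0\}}e^0\lesssim\delta^{1+1/n}. \tag{3.4}
$$
Choosing $c_0$ large and using Lemma 2.1.ii, we obtain (3.3).

**After the caustic.** Put $K=K(t_0,x_0)$ and $S_0=S(t_0,x_0)$. Take $y=x_0$ and $\tau\in(t_0,t_+)$ close to $t_0$. There is a compact convex set $K'$, containing $K$ in its interior, on which $I+t\nabla^2\psi_0>0$ for all $t\le\tau$. Then $X_t$ is an embedding of $K'$ for these times.

Choose cutoffs $\chi_0,\chi_1$ with values in $[0,1]$, supported in the interior of $K'$, with $\chi_0=1$ on $K$ and $\chi_1=1$ near $\operatorname{supp}\chi_0$. For $\alpha\in K'$, define
$$
U(t,X_t(\alpha))=\chi_1(\alpha)\nabla\psi_0(\alpha),\qquad\chi(t,X_t(\alpha))=(1-\chi_0(\alpha))^2,
$$
and set $U=0$, $\chi=1$ elsewhere. Then $\partial_tU+U\cdot\nabla U=0$ where $\chi<1$, and $D_t\chi=(u-U)\cdot\nabla\chi\lesssim e$. Thus (3.2) holds. Moreover $U=\nabla S$ near $(t_0,x_0)$.

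We apply Proposition 3.1 with $t_1=t_-$, $t_2\in(t_0,\tau)$, $c_0=S_0+\epsilon/4$ and $c_1=S_0+\epsilon/3$. We claim that
$$
e(t_-)\lesssim e^0(t_-)\quad\text{on }\{\Theta(t_-)<c_1\}. \tag{3.5}
$$
Write $x=X_{t_-}(\alpha)$, which is possible since $t_-<t_c$. If $\alpha\in K$, then $U=\nabla S$ and $\chi=0$, so (3.5) is clear. If $\alpha\notin K$, the triangle inequality for the free action gives
$$
S(t_-,x)+A(t_-,x,0)\ge F(\alpha;\tau,x_0)-\frac{g^2(\tau-t_-)^3}{24}\ge S_0+\frac\epsilon2,
$$
provided $\tau$ is close enough to $t_0$. In that case $\Theta<c_1$ forces $|\Phi-S|+z\ge c>0$. Hence $e^0\gtrsim1$, and (3.5) follows from $e\le2e^0+C$.

On $\{\Theta(t_-)<c_1\}$, both $\mathbf x$ and $\Phi$ are bounded. This set is therefore contained in a sublevel set of $\Theta^0$. By (3.4) and (3.5), the initial term in Proposition 3.1 is $O(\delta^{1+1/n})$, which proves the integral bound in (3.3). The bound on the bottom follows from Lemma 2.1.ii, since $S+A(\cdot,0)\le S_0+\epsilon/8$ near $(t_0,x_0)$. ∎

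## 4 Asymptotics in the absence of overhang

Consider classical solutions on $[0,T]$, with $T>t_+$, along a sequence $\delta\to0$. Let $\theta\geq0$ be a smooth cutoff with $\theta\le1$, equal to one on $[0,1]$ and supported in $z<2$. By Proposition 2.1, we can let $R_\delta\to\infty$ so slowly that $\delta^{-1}\int_0^T\int_{\Omega\cap B_{3R_\delta}}p\to0$. Put
$$
\mathcal T^\delta(t,x)=\frac1\delta\int 1_{\Omega(t)}\,\theta(z/R_\delta)\,(1,u)^{\otimes2}\,dz .
$$
By Lemma 2.1, a subsequence converges weakly to a nonnegative matrix of measures
$$
\mathcal T=\begin{pmatrix}\rho&m^{T}\\ m&\Sigma\end{pmatrix}.
$$
In the balances of mass and horizontal momentum, the terms containing $\theta'$ are $O(R_\delta^{-1})$, and the pressure term tends to zero. Therefore
$$
\operatorname{div}_{t,x}\mathcal T=0,\qquad\rho(0)=h_0,\qquad\int\operatorname{tr}\Sigma(t)\le\int h_0|\nabla\psi_0|^2\quad\text{for a.e. }t, \tag{4.1}
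$$
and $\rho$ is weakly continuous in time.

**Proposition 4.1.** Assume that $\int_0^T|\Omega^\sharp(t)|\,dt=o(\delta)$. Then $m=\rho\nabla S$ on $\{0<t<t_c\}$ and on $\mathcal R\cap\{t<t_+\}$. Moreover, $\rho(t)=(X_t)_\#h_0$ for $t<t_c$. For $t\le t_+$, the restriction of $\rho(t)$ to $X_t(G_t)$ is $(X_t)_\#(1_{G_t}h_0)$.

*Proof.* We work in a neighborhood $\mathcal O$ given by Corollary 3.1. Let $\mathcal B$ be the set of $(t,x)\in\mathcal O$ such that the vertical segment of fluid starting at $(x,0)$ contains a point where $\Theta\ge c_0$. Let $z^*$ be the lowest such height. It is bounded, because $\Theta<c_0$ below it. By (3.3),
$$
\eta\le\int_0^{z^*}\partial_z\Theta\,dz\le\int_0^{z^*}(|w|+C)\,dz .
$$
Hence $\int_0^{z^*}(w^2+z)\,dz\ge c>0$, and (3.3) gives $|\mathcal B|\lesssim\delta^{1+1/n}$.

By Lemma 2.1.iii, the space-time volume of fluid above $\mathcal B$ is at most $L|\mathcal B|+C\delta L^{-2}$ for every $L\ge1$. It is therefore $o(\delta)$. Every other point above $\mathcal O$ where $\Theta\ge c_0$ belongs to $\Omega^\sharp$. So the part of $\{\Theta\ge c_0\}$ above $\mathcal O$ has volume $o(\delta)$.

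We apply the Cauchy–Schwarz inequality, using the energy bound on this part and (3.3) on its complement. This gives
$$
\iint_{\{(t,x)\in\mathcal O\}}|u-\nabla S|=o(\delta),
$$
and so $m=\rho\nabla S$ on $\mathcal O$.

Finally, test the continuity equation with $\phi\circ X_{t'}^{-1}$ for $0\le t'\le t$. Here $\phi\in C_c^\infty(\mathbb R^d)$ if $t<t_c$, and $\phi\in C_c^\infty(G_t)$ in general, which is allowed because $G_t\subset G_{t'}$. This gives the formulas for $\rho$. ∎

## 5 Main results

### 5.1 Wave breaking

**Theorem 5.1.** Let $d\in\{1,2\}$ and $g>0$, and let the data satisfy Assumption 1.1. For every $T>t_c$ there exist $c,\delta_0>0$ such that, for $\delta<\delta_0$, every classical solution on $[0,T]$ satisfies
$$
\int_0^T|\Omega^\sharp(t)|\,dt\ge c\,\delta .
$$
In particular, there is no classical solution whose surface is a graph throughout $[0,T]$.

*Proof.* Suppose the conclusion fails. Then Proposition 4.1 applies along some sequence $\delta\to0$, for every small $s$. In what follows, constants do not depend on $s$.

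The tensor of freely moving particles,
$$
\mathcal T^f(t)=(X_t)_\#\big(h_0\,(1,\nabla\psi_0)^{\otimes2}\,d\alpha\big),
$$
is divergence-free. For $t_-<t\le t_+$, split it as $\mathcal T^f=\mathcal T^G+\mathcal T''$, according to whether or not $\alpha\in G_t$. Put $\mathcal T'=\mathcal T-\mathcal T^G$, and denote the entries of $\mathcal T'$ and $\mathcal T''$ with the corresponding primes.

By Proposition 4.1, $\rho'$ and $m'$ are carried by the nonregular points. Also $\mathcal T'\ge0$, because $\mathcal T\geq0$ implies $\Sigma\ge\rho\,\nabla S\otimes\nabla S$ on $\mathcal R$. By Lemma 2.2.i, the measures $\rho'$, $m'$ and $\mathcal T''$ are supported within distance $C\sqrt s$ of $X_{t_c}(0)$.

The difference $\mathcal T'-\mathcal T''=\mathcal T-\mathcal T^f$ is divergence-free and has finite mass. Its first row vanishes for $t<t_c$. Together with (4.1), this gives for a.e. $t$
$$
\int\rho'=\int\rho''\lesssim s^{d/2},\qquad\int m'=\int m'',\qquad\int\operatorname{tr}\Sigma'\le\int\operatorname{tr}\Sigma''.
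$$
With $v_c=\nabla\psi_0(0)$, it follows that
$$
\int\big(\operatorname{tr}\Sigma'-2v_c\cdot m'+|v_c|^2\rho'\big)\le\int_{\mathbb R^d\setminus G_t}|\nabla\psi_0-v_c|^2h_0\lesssim s^{1+d/2}.
$$
Put $\omega=(1,v_c)$. By positivity and the Cauchy–Schwarz inequality, $\mathcal T'-\rho'\,\omega\otimes\omega$ has total variation $O(s^{(1+d)/2})$. The same holds for $\mathcal T''-\rho''\,\omega\otimes\omega$.

Now consider the continuous function
$$
J(t)=\int\Xi(t,x)\,d(\rho''-\rho'),\qquad \frac{d^2J}{dt^2}=\int\nabla^2_{t,x}\Xi:d(\mathcal T''-\mathcal T').
$$
The measures $\rho'$ and $\rho''$ have the same mass, and $\nabla^2_{t,x}\Xi(\omega,\omega)$ varies by $O(\sqrt s)$ on their supports. Hence $|d^2J/dt^2|\lesssim s^{(1+d)/2}$. Since $J=0$ before $t_c$,
$$
|J(t_+)|\lesssim s^{5/2+d/2}.
$$
On the other hand, Lemma 2.2.iii applied to $\rho''$ and Lemma 2.2.ii applied to $\rho'$ give
$$
|J(t_+)|\ge c\,s^{2+d/2}-Cs^{21/10+d/2}.
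$$
These two bounds are incompatible for small $s$. ∎

**Remark 5.1.** The proof is unchanged, apart from replacing rates by $o(\cdot)$, for $\delta$-dependent data converging to $(\zeta_0,\psi_0)$ in $H^4$. Thus $c$ and $\delta_0$ are locally uniform, and an open set of data breaks for each small $\delta$.

### 5.2 Large time existence

We use the local theory of [1, Theorem 1.2]; see also [16, Theorem 4.16]. Let $N\geq 3$ be an integer. Suppose that the surface elevation and surface potential belong to $H^N$, that the trace of $\mathbf u$ belongs to $H^{N-1/2}$, and that the depth and the Taylor coefficient $-\partial_zp|_\Gamma$ have positive lower bounds. Then the Zakharov system has a unique local solution in this class, and the solution continues as long as these bounds persist.

Fix $N\ge20$, and let $T_\delta^*$ be the maximal existence time. On compact subintervals of $[0,T_\delta^*)$, this is a classical solution.

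**Theorem 5.2.** Let $T<t_c$; Assumption 1.1 is not needed. For small $\delta$ one has $T_\delta^*>T$. Uniformly on $[0,T]\times\mathbb R^d$, the depth divided by $\delta$ equals $(X_t)_\#h_0+O(\delta)$, and $u=\nabla S+O(\delta)$.

*Proof.* **Step 1: an approximate solution.** For a large integer $L$, put
$$
\Phi^a=-g\delta t+\sum_{j\le L}\frac{(-1)^jz^{2j}}{(2j)!}\Delta_x^j\varphi,\qquad\varphi=\sum_{j\le L}\delta^j\varphi^{(j)},\qquad\zeta^a=\sum_{j\le L}\delta^j\zeta^{(j)} .
$$
Expand in powers of $\delta$ the initial conditions and the two boundary conditions on $z=\delta(1+\zeta^a)$. At order zero, $\varphi^{(0)}=S$ and $1+\zeta^{(0)}=(X_t)_\#h_0$.

At order $j$, the quantity $(\partial_t+\nabla S\cdot\nabla)\varphi^{(j)}$ is determined by the terms of lower order. The quantity $\partial_t\zeta^{(j)}+\nabla\cdot(\zeta^{(j)}\nabla S)$ is determined by these terms and $\varphi^{(j)}$. Since $T<t_c$, these transport equations have solutions in $C^\infty([0,T];H^\infty)$.

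Now divide $t$, $\mathbf x$ and $\Phi$ by $\delta$. The surface becomes $z=h=1+\zeta$, gravity becomes $\mathfrak g=g\delta$, and the time interval becomes $[0,T/\delta]$. With $\pi=p+\mathfrak g(z-1)$,
$$
D_t\mathbf u+\nabla\pi=0,\qquad\pi|_\Gamma=\mathfrak g\zeta .
$$
The functions $\mathbf u^a=\nabla\Phi^a$ and $\pi^a=-\partial_t\Phi^a-\frac12|\mathbf u^a|^2-\mathfrak g$ are polynomials in $z$, so they are defined on the exact domain. They satisfy the momentum equation and the bottom condition exactly. The other conditions hold up to $O(\delta^{L-2})$ in every Sobolev norm. Derivatives of order $j$ of $\zeta^a,\mathbf u^a,\pi^a$ are $O(\delta^j)$, and $\partial_z\pi^a=O(\delta^2)$ by parity.

**Step 2: the bootstrap.** Flatten the domain onto $\mathbb R^d\times(0,1)$ by $(x,z)\mapsto(x,\sigma)$, where $\sigma=zh$. Write $\partial_i^\sigma$ for the transported derivatives. Suppose that, on some initial time interval,
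$$
\|\zeta-\zeta^a\|_{H^{N-1}}+\|\mathbf u-\mathbf u^a\|_{H^{N-1}}\le\delta^2. \tag{5.1}
$$
By elliptic regularity, this holds with room to spare at $t=0$. In $W^{N-6,\infty}$ we then have $\nabla\zeta,\partial_t\zeta,\nabla\mathbf u=O(\delta)$ and $\nabla^2\mathbf u=O(\delta^2)$.

The function $\pi'=\pi-\mathfrak g\zeta$ solves $-\Delta\pi'=\operatorname{tr}(\nabla\mathbf u)^2+\mathfrak g\Delta\zeta$ in the fluid domain. It has a homogeneous Dirichlet condition at the surface and a homogeneous Neumann condition at the bottom. The maximum principle and Schauder estimates give $\nabla\pi=O(\delta^2)$ in $W^{N-6,\infty}$. Thus $\partial_t\mathbf u=O(\delta)$, and differentiating the flattened problem in time gives $\partial_t\nabla\pi'=O(\delta^2)$. The Taylor coefficient $\mathfrak a=\mathfrak g-\partial_z^\sigma\pi|_{z=1}$ therefore satisfies
$$
\mathfrak a=\mathfrak g+O(\delta^2),\qquad\nabla_{t,x}\mathfrak a=O(\delta^2). \tag{5.2}
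$$
Put $\mathcal N=\|\mathbf u\|_{H^N}+\delta^{1/2}\|\zeta\|_{H^N}$. The tame $H^N$ estimate for the same problem, written in divergence form, gives $\|\pi\|_{H^N}\lesssim\delta^{1/2}\mathcal N$.

**Step 3: the top-order estimate.** For a horizontal derivative $\partial^\nu$ of order $N$, we use Alinhac's unknown [2], as in [19]:
$$
\dot f=\partial^\nu f-\partial^\nu\sigma\,\partial_z^\sigma f .
$$
For $i\in\{t,x,z\}$ one has $(\partial_i^\sigma f)^{\displaystyle\cdot}=\partial_i^\sigma\dot f+\mathcal C_i(f)$. Each term of $\mathcal C_i(f)$ is a bounded coefficient times a product of one factor $\partial^{\nu_0}\partial_zf$ and some factors $\partial^{\nu_j}\nabla_{t,x,z}\sigma$ with $\nu_j\ne0$. The orders sum to $N$, and each is at most $N-1$.

Take $f=\mathbf u$ or $f=\pi$, and estimate the factor of highest order in $L^2$.

- If this factor contains $f$, it is $O(\mathcal N)$, and another factor is $O(\delta)$.
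- If it contains $\sigma$, it is $O(\delta^{-1/2}\mathcal N)$. The remaining product is $O(\delta^2)$, because it contains a second derivative of $\mathbf u$, or a derivative of $\pi$, or two factors of size $O(\delta)$.

The Leibniz terms of $\mathbf u\cdot\nabla^\sigma\mathbf u$ are also $O(\delta\mathcal N)$. We obtain
$$
\|D_t\dot{\mathbf u}+\nabla^\sigma\dot\pi\|_{L^2}+\|\nabla^\sigma\!\cdot\dot{\mathbf u}\|_{L^2}\lesssim\delta\mathcal N,\qquad\|\dot\pi\|_{L^2}\lesssim\delta^{1/2}\mathcal N .
$$
On the bottom, $\dot w=0$. On the surface, with $\mathbf n=(-\nabla\zeta,1)$,
$$
\dot\pi=\mathfrak a\,\partial^\nu\zeta,\qquad(\partial_t+u\cdot\nabla)\partial^\nu\zeta=\dot{\mathbf u}\cdot\mathbf n+O_{L^2}(\delta^{1/2}\mathcal N).
$$
Green's formula and (5.2) show that
$$
E=\sum_{|\nu|=N}\Big(\iint h|\dot{\mathbf u}|^2+\int\mathfrak a\,|\partial^\nu\zeta|^2\Big)\qquad\text{satisfies}\qquad\frac{dE}{dt}\lesssim\delta\mathcal N^2 .
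$$
To justify this computation, compose $\partial^\nu$ with a mollifier in $x$. The extra terms are commutators of the mollifier with a Lipschitz coefficient, applied to one horizontal derivative of an $L^2$ function. They vanish in the limit by Friedrichs' lemma.

Incompressibility and irrotationality express $\partial_z\mathbf u$ in terms of $\nabla_x\mathbf u$ and $\nabla\sigma$. Together with the conserved energy, which is $O(\delta^{-d})$, this gives $\mathcal N^2\lesssim E+\delta^{-d}$. By Gronwall's lemma, $\mathcal N\lesssim\delta^{-d/2}$ for $t\le T/\delta$.

**Step 4: the low-order estimate.** Put $\mathbf v=\mathbf u-\mathbf u^a$ and $\tilde\zeta=\zeta-\zeta^a$. In the fluid,
$$
D_t\mathbf v+\mathbf v\cdot\nabla\mathbf u^a+\nabla(\pi-\pi^a)=0 .
$$
Up to the residuals of Step 1, $\mathbf v$ is divergence-free and, on the surface,
$$
\pi-\pi^a=\mathfrak b\,\tilde\zeta,\qquad\mathbf v\cdot\mathbf n=(\partial_t+u^a\cdot\nabla)\tilde\zeta+O(\delta|\tilde\zeta|).
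$$
Here $\mathfrak b=\mathfrak g-\int_0^1\partial_z\pi^a(1+\zeta^a+r\tilde\zeta)\,dr$ also satisfies (5.2). Hence $E_0=\int_\Omega|\mathbf v|^2+\int\mathfrak b\,\tilde\zeta^2$ obeys
$$
\frac{dE_0}{dt}\lesssim\delta E_0+\delta^{L-4},\qquad\text{so that}\qquad E_0\lesssim\delta^{L-5}.
$$

**Step 5.** Interpolate between Steps 3 and 4. For large $L$, the left-hand side of (5.1) is $O(\delta^3)$, which closes the bootstrap. The bounds obtained and Bernoulli's equation control all the quantities in the continuation criterion. So the solution exists up to $T/\delta$, and (5.1) gives the error estimates. ∎

Combining the two theorems, we obtain the announced result.

**Corollary 5.1.** Under Assumption 1.1, $\displaystyle\lim_{\delta\to0}T_\delta^*=t_c$.

## A Nondimensionalization and admissible data

**Scaling.** In the shallow-water variables of [3], our problem has $\mu=\delta^2$, $\varepsilon=\gamma=1$ and $\beta=0$. The initial potential is $\mathrm{Fr}\,\psi_0$, where $\mathrm{Fr}=(g\delta)^{-1/2}=g^{-1/2}\mu^{-1/4}$ is the Froude number. These data lie outside the bounded families considered there. In those variables, Corollary 5.1 gives the lifespan $(t_c+o(1))/\mathrm{Fr}$.

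If instead depth and gravity are normalized to one, the initial elevation is $\zeta_0(\delta x)$ and the initial velocity is $\mathrm{Fr}\,\nabla\psi_0(\delta x)$ to leading order. All their derivatives of positive order tend uniformly to zero.

**Genericity.** Both parts of Assumption 1.1 are open conditions. For density, place the origin at a minimum point of $\lambda$, with the $a$-axis along an eigenvector, and put $Q=a^2/2+b^2/4$. Then
$$
\nabla^2e^{-Q}\ge-e^{-Q}\operatorname{diag}(1,\tfrac12),
$$
with equality at the origin. Hence $\psi_0+\eta e^{-Q}$ satisfies **i** for every $\eta>0$. A small change of $\zeta_0$ then gives **ii**.

**Examples.** For $d=1$, take $\psi_0=e^{-x^2/2}$ and any admissible $\zeta_0$ with $\zeta_0'(0)\ne0$; then $t_c=1$. For $d=2$, take $\psi_0=(1+\eta ab^2)e^{-Q}$ with $\eta\ne0$ small. The assumption then holds with $\zeta_0=0$, so that an initially flat surface breaks.
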